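\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\hdim}{\operatorname{dim}_{\mathcal H}}
\newcommand{\fdim}{\operatorname{dim}_{\mathrm F}}
\newcommand{\Diff}{\operatorname{Diff}}
\newcommand{\spt}{\operatorname{spt}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\jap}[1]{\langle #1\rangle}
\newcommand{\bj}{\mathbf{j}}
\newcommand{\eone}{\mathbf{e}_1}
\newcommand{\hyp}{\mathbf{K}}
\newcommand{\Salem}{\mathscr{S}}
\newcommand{\ana}{\boldsymbol{\Sigma}^1_1}
\newcommand{\eps}{\varepsilon}

\title{On sets diffeomorphic to Salem sets}
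\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In this paper we study which sets can be turned into Salem sets by a change of coordinates. We first show that every Borel subset of $\R^d$ is mapped onto a Salem set by a $C^2$ diffeomorphism. We then show that two derivatives are the exact threshold: for every $s\in(0,d)$ there is a compact set of dimension $s$ with no Salem image under a $C^r$ diffeomorphism, for any $r>2$. For such $r$, the largest proportion of the Hausdorff dimension that can always be recovered as Fourier dimension is $2/r$, which answers a question of Ekstr\"om. Finally, we prove that for $2<r\le\infty$ the compact sets that are $C^r$-diffeomorphic to a Salem set form a $\ana$-complete family, so that they admit no Borel characterization.
\end{abstract}

{\renewcommand{\thefootnote}{}\footnotetext{2020 \textit{Mathematics Subject Classification}: Primary: 42B10, 03E15; Secondary: 28A78, 28A80, 60G15.}}

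\tableofcontents

\section{Introduction}

Two notions of dimension can be read off the Fourier transforms of the measures carried by a Borel set $A\subset\R^d$. Decay in the mean gives the Hausdorff dimension $\hdim(A)$. Pointwise decay gives the Fourier dimension $\fdim(A)$, which is never larger. When the two agree, $A$ is a \textit{Salem set}.

Hausdorff dimension does not depend on the choice of coordinates, but Fourier dimension does: in the plane it is $0$ for a segment and $1$ for a circular arc. It is therefore natural to ask whether the Salem property says anything about the geometry of a set, or only about its position in $\R^d$.

Salem sets of fractional dimension go back to Salem \cite{Salem}, and explicit ones were found by Kaufman \cite{Kaufman81} and by Fraser and Hambrook \cite{FH}. Kahane \cite[Ch.\ 17 and 18]{Kahane} discovered that fractional Brownian motion maps an arbitrary compact set onto a Salem set. His maps are nowhere differentiable, and in general they change the Hausdorff dimension. Bluhm \cite{Bluhm} obtained Salem sets as bi-Lipschitz perturbations of certain self-similar sets. The strongest general result we know of is due to Ekstr\"om \cite{Ekstrom}: for every Borel set $A\subset\R$ and every $r\ge1$ there is a $C^r$ diffeomorphism $f$ with $\fdim(f(A))\ge\hdim(A)/r$. In particular, Borel subsets of the line are $C^1$-diffeomorphic to Salem sets. His construction widens the gaps of a linear Cantor set at random. He asked whether there is a set for which the bound $\hdim(A)/r$ cannot be improved.

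For smoother maps the known results concern special sets. Nonlinear images of many self-similar measures have polynomial Fourier decay (\cite{Kaufman84,MS}; see \cite{Sahlsten} for a survey of this area). On the other hand, Denson \cite{Denson} recently proved that a smooth $m$-dimensional submanifold of $\R^d$ can be Salem only if its codimension is bounded in terms of a Radon--Hurwitz number. For example, no smooth curve in $\R^3$ is Salem.

Descriptive set theory measures how simple a characterization of a class of sets can be. Marcone and Valenti \cite{MV}, answering a question of Slaman, proved that the closed Salem sets form a $\boldsymbol\Pi^0_3$-complete family. In particular this family is Borel, in contrast with the closed sets of uniqueness (see \cite{KL}).

In this paper we consider the coordinate-free version of the Salem property, for every ambient dimension $d$ and every degree of smoothness $r$. Let $\Diff^r$ be the group of $C^r$ diffeomorphisms of $\R^d$, let $\hyp([0,1]^d)$ be the hyperspace of compact subsets of the cube, and put
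\begin{gather*}
\Salem^r:=\{K\in\hyp([0,1]^d): f(K)\text{ is Salem for some }f\in\Diff^r\},\\
\Theta(r):=\inf_A\ \sup_{f\in\Diff^r}\frac{\fdim(f(A))}{\hdim(A)},
\end{gather*}
where $A$ ranges over the Borel subsets of $\R^d$ with $\hdim(A)>0$. The main results are collected below.
\begin{center}
\renewcommand{\arraystretch}{1.5}
\begin{tabular}{|c|c|c|c|}
\hline
smoothness & $\Theta(r)$ & $\Salem^r$ & reference\\
\hline
$1\le r\le2$ & $1$ & all compact sets & Theorem \ref{thm:C2}\\
$2<r<\infty$ & $2/r$ & $\ana$-complete & Corollary \ref{cor:theta}, Theorem \ref{thm:complete}\\
$r=\infty$ & $0$ & $\ana$-complete & Corollary \ref{cor:theta}, Theorem \ref{thm:complete}\\
\hline
\end{tabular}
\end{center}

The first row comes from our main theorem: \textit{every Borel subset of $\R^d$ is mapped onto a Salem set by a diffeomorphism arbitrarily close to the identity in the $C^2$ norm}. In particular, Denson's obstruction disappears for $C^2$ submanifolds. The second column gives a negative answer to Ekstr\"om's question for every $r>1$ and every set of positive dimension, and identifies the optimal factor.

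The threshold $r=2$ is sharp for sets of every dimension $s\in(0,d)$ (Theorem \ref{thm:rigid}). Above it, being diffeomorphic to a Salem set becomes as complicated as its definition allows. Although $\Theta(\infty)=0$, every Borel set of positive Hausdorff dimension has a real-analytic image of positive Fourier dimension (Theorem \ref{thm:analytic}).

\medskip

Section \ref{sec:background} fixes the notation. In Section \ref{sec:positive} we prove the lower bounds. We use the moment method of Salem and Kahane, and the new ingredient is a counting lemma which exploits the first moments of clusters of points. In Section \ref{sec:negative} we prove the upper bounds, and we construct Salem sets that lose Fourier dimension under nonlinear maps. These sets are the building blocks for the completeness result of Section \ref{sec:complexity}.

\section{Background}\label{sec:background}

We write $e(u):=e^{2\pi iu}$ and $\jap\xi:=1+|\xi|$. The distance from $u\in\R$ to $\Z$ is $\|u\|$, the closed ball with center $x$ and radius $h$ is $B(x,h)$, and $\eone$ is the first coordinate vector. The expressions $X\lesssim Y$ and $X=O(Y)$ mean $|X|\le CY$. The constant $C$ may depend on the data fixed in the argument, but not on the scales $\rho,\delta$ or on the frequency.

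The Fourier transform of a finite measure is $\widehat\mu(\xi):=\int e(-\xi\cdot x)\,d\mu(x)$. As in \cite{MV}, the \textit{Fourier dimension} of $A\subset\R^d$ is the supremum of the $t\in[0,d]$ such that $|\widehat\mu(\xi)|\lesssim\jap\xi^{-t/2}$ for some probability measure $\mu$ with $\spt\mu\subset A$. Some authors only require $\mu(A)=1$. This makes no difference here, as our lower bounds come from compact subsets and our counterexamples are compact.

A compactly supported probability measure $\mu$ is \textit{$s$-Frostman} if $\mu(B(x,h))\lesssim h^s$ for all $x$ and $h$. If $A$ is Borel and $0<s<\hdim(A)$, then $A$ contains the support of an $s$-Frostman measure \cite[Thm.\ 8.8]{Mattila}. In the other direction, if $\mu\ne0$ is a finite measure with compact support and $0<t<d$, then
\begin{equation}\label{eq:energy}
\int\jap\xi^{t-d}|\widehat\mu(\xi)|^2\,d\xi<\infty\quad\Longrightarrow\quad\hdim(\spt\mu)\ge t.
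\end{equation}
Moreover $\fdim\le\hdim$ (see \cite[Ch.\ 8 and 12]{Mattila} for both facts). The Fourier dimension is monotone and invariant under invertible affine maps. We also need its stability on closed sets.

\begin{theorem}[{\cite[Prop.\ 5]{EPS}}]\label{thm:stable}
For finitely or countably many closed sets $A_n\subset\R^d$ we have $\fdim(\bigcup_nA_n)=\sup_n\fdim(A_n)$.
\end{theorem}

Let $r=m+\alpha\ge1$, with $m\in\N$ and $0\le\alpha<1$. A map is of class $C^r$ if it has $m$ continuous derivatives and, when $\alpha>0$, the $m$-th one is locally $\alpha$-H\"older. We denote the usual global norm by $\|\cdot\|_{C^r}$. For $1\le r\le\infty$, the group $\Diff^r$ consists of the $C^r$ bijections of $\R^d$ whose derivative is everywhere invertible. Such maps are bi-Lipschitz on bounded sets, so they preserve the Hausdorff dimension.

For descriptive set theory we follow \cite{Kechris}. The space $\hyp(X)$ carries the Vietoris topology. A subset of a Polish space is $\ana$ if it is a projection of a Borel set. It is \textit{$\ana$-complete} if, in addition, every $\ana$ subset of a zero-dimensional Polish space is a continuous preimage of it. Such a set is not Borel. The trees $T\subset\N^{<\N}$ that have an infinite branch form a $\ana$-complete set \cite[Thm.\ 27.1]{Kechris}.

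\begin{theorem}[{\cite[Sec.\ 5]{MV}}]\label{thm:MV}
The Salem sets form a $\boldsymbol\Pi^0_3$ subset of $\hyp(\R^d)$.
\end{theorem}

\section{Salem images of Borel sets}\label{sec:positive}

In this section we work with random maps $W\colon\R^n\to\R^d$ of the form
\[
W(x):=\sum_{m\in\Z^n}w_m\bigl(X_m\cos(2\pi m\cdot x)+Y_m\sin(2\pi m\cdot x)\bigr),
\]
where $w_m\ge0$ and the $X_m,Y_m$ are independent standard Gaussian vectors in $\R^d$. For $2\le r<\infty$ we denote by $W_r$ the series with weights
\[
w_m:=\jap m^{-r-n/2}\bigl(\log(2+|m|)\bigr)^{-2}.
\]
The first two lemmas are standard in the theory of random series \cite{Kahane}.

\begin{lemma}\label{lem:regular}
Almost surely $\|W_r\|_{C^r}<\infty$.
\end{lemma}
\begin{proof}
For $j\ge1$ let $S_j$ be the part of the series with $2^{j-1}\le\jap m<2^j$. Each coordinate of $S_j(x)$ is a centered Gaussian with variance $O(2^{-2jr}j^{-4})$. By Bernstein's inequality, $\|S_j\|_\infty$ is at most twice the maximum of $|S_j|$ over a fixed grid of $O(2^{jn})$ points. Hence $\mathbb E\|S_j\|_\infty\lesssim2^{-jr}j^{-3/2}$. The same inequality gives $\|S_j\|_{C^r}\lesssim2^{jr}\|S_j\|_\infty$, so $\sum_j\mathbb E\|S_j\|_{C^r}<\infty$.
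\end{proof}

For $k$-tuples $x=(x_1,\dots,x_k)$ and $y=(y_1,\dots,y_k)$ of points of $\R^n$, put
\[
V(x,y):=\sum_{m\in\Z^n}w_m^2\Bigl|\sum_{i\le k}\bigl(e(m\cdot x_i)-e(m\cdot y_i)\bigr)\Bigr|^2.
\]
If $\Psi$ is smooth and $\Z^n$-periodic, and $\widehat\Psi(m)=0$ whenever $w_m=0$, then the Cauchy--Schwarz inequality gives
\begin{equation}\label{eq:CS}
\Bigl|\sum_{i\le k}\bigl(\Psi(x_i)-\Psi(y_i)\bigr)\Bigr|^2\le V(x,y)\sum_{w_m\ne0}w_m^{-2}|\widehat\Psi(m)|^2.
\end{equation}

\begin{lemma}\label{lem:moment}
Let $W$ be almost surely continuous and let $\mu$ be a compactly supported probability measure on $\R^n$. Suppose that, for some $k\ge1$ and $\gamma>d$,
\[
\mu^{2k}\{(x,y):V(x,y)\le\delta^2\}\lesssim\delta^\gamma\qquad(0<\delta<1).
\]
Let $g\colon\R^n\to\R^d$ be continuous and let $0<b<(\gamma-d)/(2k)$. Then, almost surely, the image $\nu$ of $\mu$ under $g+W$ satisfies $\sup_\xi\jap\xi^b|\widehat\nu(\xi)|<\infty$.
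\end{lemma}
\begin{proof}
The variable $\xi\cdot\sum_i(W(x_i)-W(y_i))$ is a centered Gaussian with variance $|\xi|^2V(x,y)$. We expand $|\widehat\nu(\xi)|^{2k}$ as an integral and split it at $V=|\xi|^{-2+2\eps}$. For $|\xi|>1$ and $0<\eps<1$ this gives
\[
\mathbb E|\widehat\nu(\xi)|^{2k}\le\int\exp(-2\pi^2|\xi|^2V)\,d\mu^{2k}\lesssim|\xi|^{-(1-\eps)\gamma}+\exp(-|\xi|^{2\eps}).
\]
Taking $\eps$ small, we see that $\jap\xi^b\widehat\nu(\xi)$ belongs to $L^{2k}(\R^d)$ almost surely. For such an outcome, choose $\theta\in C_c^\infty(\R^d)$ equal to $1$ on $\spt\nu$. Then $\widehat\nu=\widehat\theta*\widehat\nu$, and the claim follows from H\"older's inequality and $\jap\xi\le\jap{\xi-\eta}\jap\eta$.
\end{proof}

We thus have to count the configurations $(x,y)$ that smooth functions cannot tell apart. Suppose this holds down to the scale $\rho$. Then each $y_i$ must be within $O(\rho)$ of some $x_l$, and for an $s$-Frostman measure this costs $\rho^{sk}$. This is the kind of estimate used in \cite{Kahane,Ekstrom}. The next lemma doubles the exponent. The idea is that a close pair either lies near another pair, which is unlikely, or is isolated, and then its difference vector can be measured very accurately.

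\begin{lemma}\label{lem:key}
Let $s>0$, let $\mu$ be $s$-Frostman with support $E\subset\R^n$, and fix $q>2$ and integers $k,L\ge1$. For $\rho>0$ let $\Omega_\rho$ be the set of $(x,y)\in E^k\times E^k$ such that
\begin{equation}\label{eq:test}
\Bigl|\sum_{i\le k}\Bigl(\psi\Bigl(\frac{x_i-z}h\Bigr)-\psi\Bigl(\frac{y_i-z}h\Bigr)\Bigr)\Bigr|\le\|\psi\|_{C^L}\Bigl(\frac\rho h\Bigr)^q
\end{equation}
for all $z\in E$, all $h\in(0,1/4]$ and all smooth $\psi$ supported in $B(0,1)$. Then
\[
\mu^{2k}(\Omega_\rho)\lesssim\rho^{2sk}.
\]
\end{lemma}
\begin{proof}
We may assume that $\rho$ is small. Fix a smooth $\chi\colon\R^n\to[0,1]$ that is supported in $B(0,1)$ and equal to $1$ on $B(0,1/2)$. Let $(x,y)\in\Omega_\rho$.

\textit{Step 1: matching the points.} Let $h:=R\rho$, where $R\ge1$ is a constant to be chosen. Join two of the $2k$ labeled points if their distance is less than $h/(2k)$. Let $P$ be a connected component of this graph and let $z\in P$. The diameter of $P$ is at most $(2k-1)h/(2k)$, so
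\[
\psi(u):=1-\prod_{p\in P}\Bigl(1-\chi\Bigl(2k\Bigl(u-\frac{p-z}h\Bigr)\Bigr)\Bigr)
\]
is supported in $B(0,1)$. Also $\|\psi\|_{C^L}\le C_0$, where $C_0$ depends only on $k,L,\chi$. The function $\psi((\cdot-z)/h)$ equals $1$ on $P$ and $0$ at the remaining points. Choose $R$ with $R^q>C_0$. Then \eqref{eq:test} shows that $P$ contains as many $x_i$'s as $y_i$'s.

The set $\Omega_\rho$ is invariant under permutations of the $y_i$'s. At the cost of a factor $k!$, it is therefore enough to estimate the measure of
\[
\Omega':=\{(x,y)\in\Omega_\rho:|x_i-y_i|\le R\rho\text{ for all }i\}.
\]

\textit{Step 2: locating $y_i$.} Let $(x,y)\in\Omega'$. Let $h_i$ be the minimum of $1/4$ and of the numbers $|x_i-x_l|/2$ with $l<i$, and put $H_i:=\max\{h_i,\rho\}$. We claim that $y_i$ lies in a ball of radius $O(\rho^qH_i^{1-q})$ whose center depends only on $x$ and on $y_{i+1},\dots,y_k$.

If $h_i<2R\rho$, the ball $B(x_i,R\rho)$ will do. Otherwise, consider the vector-valued function
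\[
\Psi(u):=(u-x_i)\,\chi\Bigl(\frac{u-x_i}{h_i}\Bigr).
\]
We have $\Psi(x_i)=0$ and $\Psi(y_i)=y_i-x_i$. For $l<i$, both $x_l$ and $y_l$ are at distance at least $h_i$ from $x_i$, so $\Psi$ vanishes there. Applying \eqref{eq:test} to the coordinates of $u\chi(u)$, with $z=x_i$ and $h=h_i$, we obtain
\[
\Bigl|y_i-x_i+\sum_{l>i}\bigl(\Psi(y_l)-\Psi(x_l)\bigr)\Bigr|\lesssim h_i\Bigl(\frac\rho{h_i}\Bigr)^q.
\]
This proves the claim.

\textit{Step 3: integration.} Fix $x$ and integrate in $y_1$, then in $y_2$, and so on. By Step 2 and the Frostman condition,
\[
\mu^{2k}(\Omega')\lesssim\rho^{qsk}\int\prod_{i\le k}H_i^{-(q-1)s}\,d\mu^k(x).
\]
The number $H_i$ depends only on $x_1,\dots,x_i$. For fixed $x_1,\dots,x_{i-1}$ we have $\mu\{x_i:H_i\le t\}\lesssim t^s$ for all $t>0$. Since $H_i\ge\rho$ and $q>2$,
\[
\int H_i^{-(q-1)s}\,d\mu(x_i)\lesssim\sum_{j\ge0}(2^j\rho)^{(2-q)s}\lesssim\rho^{(2-q)s}.
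\]
Integrating in $x_k$, then in $x_{k-1}$, and so on, we get $\mu^{2k}(\Omega')\lesssim\rho^{qsk}\rho^{(2-q)sk}=\rho^{2sk}$.
\end{proof}

\begin{theorem}\label{thm:random}
Let $2\le r<\infty$ and let $g\colon\R^n\to\R^d$ be continuous.
\begin{enumerate}
\item If $s>0$ and $\mu$ is $s$-Frostman on $\R^n$, then almost surely its image $\nu$ under $g+W_r$ satisfies $\sup_\xi\jap\xi^b|\widehat\nu(\xi)|<\infty$ for every $b<s/r$.
\item If $A\subset\R^n$ is Borel, then almost surely
\[
\fdim\bigl((g+W_r)(A)\bigr)\ge\min\Bigl\{d,\frac2r\hdim(A)\Bigr\}.
\]
\end{enumerate}
\end{theorem}
\begin{proof}
The second statement follows from the first one, applied to $s$-Frostman measures on $A$ for a sequence $s\uparrow\hdim(A)$. To prove the first one we split $\mu$ into finitely many pieces, and so assume that $E:=\spt\mu$ has diameter at most $1/4$.

Fix $q>r$, an integer $L>q+n$, and a large $k$. Let $\psi,z,h$ be as in Lemma \ref{lem:key}, and let $\Psi$ be the periodization of $\psi((\cdot-z)/h)$. The two functions agree on $E$, and $|\widehat\Psi(m)|\lesssim\|\psi\|_{C^L}h^n\jap{hm}^{-L}$. Since $w_m^{-2}\lesssim\jap m^{2q+n}$, we have, uniformly in $\psi,z,h$,
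\[
\sum_mw_m^{-2}|\widehat\Psi(m)|^2\lesssim\|\psi\|_{C^L}^2h^{2n}\sum_m\jap m^{2q+n}\jap{hm}^{-2L}\lesssim\|\psi\|_{C^L}^2h^{-2q}.
\]
By \eqref{eq:CS}, every $(x,y)\in E^k\times E^k$ with $V(x,y)\le\delta^2$ belongs to $\Omega_\rho$, where $\rho=C\delta^{1/q}$. By Lemma \ref{lem:key}, the hypothesis of Lemma \ref{lem:moment} holds with $\gamma=2sk/q$. This gives the conclusion for $b<s/q-d/(2k)$. We now let $k\to\infty$ and $q\downarrow r$ along sequences.
\end{proof}

\begin{theorem}\label{thm:C2}
Let $A\subset\R^d$ be Borel, $2\le r<\infty$ and $\eps>0$. There is $f\in\Diff^r$ with
\[
\|f-\id\|_{C^r}<\eps\qquad\text{and}\qquad\fdim(f(A))\ge\frac2r\hdim(A).
\]
In particular, $f(A)$ is Salem for some $f\in\Diff^2$ with $\|f-\id\|_{C^2}<\eps$.
\end{theorem}
\begin{proof}
Apply Theorem \ref{thm:random} with $n=d$ and $g=l\cdot\id$, for all integers $l\ge1$. By affine invariance, almost surely all the maps $f_l:=\id+W_r/l$ satisfy the dimension bound. By Lemma \ref{lem:regular}, $\|f_l-\id\|_{C^r}\to0$. For large $l$ the map $f_l-\id$ is a contraction, so $f_l\in\Diff^r$. If $r=2$, then $\fdim(f_l(A))\ge\hdim(A)=\hdim(f_l(A))$.
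\end{proof}

This bound tends to $0$ as $r\to\infty$. A cruder count shows that some decay survives for real-analytic maps.

\begin{theorem}\label{thm:analytic}
For every Borel set $A\subset\R^d$ there is a real-analytic diffeomorphism $f$ of $\R^d$ such that $\fdim(f(A))\ge\hdim(A)^2/(200d)$.
\end{theorem}
\begin{proof}
We may assume $\hdim(A)>0$. Let $0<s<\hdim(A)$ and let $\mu$ be $s$-Frostman, with support $E\subset A$ of diameter at most $1/4$. Put $p:=\lceil12d/s\rceil$ and $k:=p^2+p$. Let $W$ have weights $w_m=1$ for $m\in[-p,p]^d$ and $w_m=0$ otherwise. We claim that
\begin{equation}\label{eq:poly}
\mu^{2k}\{V\le\delta^2\}\lesssim\delta^{sp/4}\le\delta^{3d}.
\end{equation}
Let $\rho:=\delta^{1/(4p)}$. If no $p$ of the points $y_i$ are pairwise more than $\rho$ apart, then fewer than $p$ of them form a $\rho$-net for the others. These configurations have measure $O(\rho^{s(k-p)})=O(\delta^{sp/4})$.

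By symmetry, it remains to treat the configurations in which $y_1,\dots,y_p$ are pairwise more than $\rho$ apart. Fix such an $(x,y)\in E^k\times E^k$ with $V(x,y)\le\delta^2$, and consider
\[
\Psi(u):=\prod_{i\le p}\ \sum_{a\le d}\sin^2\bigl(\pi(u-y_i)_a\bigr).
\]
This trigonometric polynomial has frequencies in $[-p,p]^d$ and bounded coefficients. It vanishes at $y_1,\dots,y_p$, and $\Psi(u)\ge\prod_{i\le p}|u-y_i|^2$ on $E$. Suppose that $y'\in E^k$ agrees with $y$ after the first $p$ entries and that $V(x,y')\le\delta^2$. Applying \eqref{eq:CS} to $(x,y)$ and to $(x,y')$, we get $\sum_{l\le p}\Psi(y'_l)\lesssim\delta$. At most one of $y_1,\dots,y_p$ is within $\rho/2$ of $y_l'$, so
\[
\min_{i\le p}|y_l'-y_i|^2\lesssim\delta\rho^{-2p}=\delta^{1/2}\qquad(l\le p).
\]
The possible $(y_1',\dots,y_p')$ therefore form a set of $\mu^p$-measure $O(\delta^{sp/4})$, and Fubini's theorem gives \eqref{eq:poly}.

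By Lemma \ref{lem:moment} and the proof of Theorem \ref{thm:C2}, there is a diffeomorphism $f=\id+W/l$ with $\fdim(f(A))\ge2d/k\ge d/p^2\ge s^2/(169d)$. It suffices to take $s$ close to $\hdim(A)$.
\end{proof}

\section{Obstructions beyond two derivatives}\label{sec:negative}

We now turn to upper bounds. They all rest on the following localization argument, which is of the same type as Knapp's example (compare \cite{Denson}). Call a set \textit{$\rho$-sparse} if its points are at mutual distance at least $\rho\log(1/\rho)$.

\begin{lemma}\label{lem:obstruction}
Let $f\in\Diff^1$, let $K\subset\R^d$ be compact, and let $s>0$ and $\beta>1$. Suppose that, for a sequence of scales $\rho\to0$, the set $K$ is covered by $O(\rho^{-s})$ balls $B(z,\rho)$ whose centers form a $\rho$-sparse set. Suppose also that for each center $z$ there is $\xi$ with
\begin{equation}\label{eq:resonance}
|\xi|\gtrsim\rho^{-\beta}\qquad\text{and}\qquad\|\xi\cdot(f(x)-f(z))\|\le1/6\quad\text{for all }x\in K\cap B(z,\rho).
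\end{equation}
Then $\fdim(f(K))\le2s/\beta$.
\end{lemma}
\begin{proof}
Let $\nu$ be a probability measure on $f(K)$ with $|\widehat\nu(\xi)|\lesssim\jap\xi^{-t/2}$. At each scale choose a center $z$ with $\nu(f(B(z,\rho)))\gtrsim\rho^s$, and let $\xi$ be as in \eqref{eq:resonance}.

Let $\Lambda$ be a bi-Lipschitz constant for $f$ on a neighborhood of $K$. Fix $\theta\in C_c^\infty(\R^d)$ with $\theta\ge0$ and $\theta=1$ on $B(0,\Lambda)$, and put $\theta_\rho(y):=\theta((y-f(z))/\rho)$. For small $\rho$, the function $\theta_\rho\circ f$ equals $1$ on $K\cap B(z,\rho)$ and, by sparseness, vanishes on the rest of $K$. As $\cos(2\pi/6)=1/2$, it follows that $|\widehat{\theta_\rho\nu}(\xi)|\gtrsim\rho^s$. On the other hand,
\[
|\widehat{\theta_\rho\nu}(\xi)|\le\int|\widehat\theta(\eta)|\,|\widehat\nu(\xi-\eta/\rho)|\,d\eta\lesssim|\xi|^{-t/2}+\int_{|\eta|>\rho|\xi|/2}|\widehat\theta(\eta)|\,d\eta\lesssim\rho^{\beta t/2},
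\]
because $\rho|\xi|\gtrsim\rho^{1-\beta}$ and $\widehat\theta$ decays rapidly. Letting $\rho\to0$ gives $\beta t/2\le s$.
\end{proof}

For sets of small dimension, the frequencies $\xi$ are supplied by Dirichlet's theorem. This use of Diophantine approximation is classical in the study of differentiable images of thin sets; see for instance \cite{Kaufman72}.

\begin{proposition}\label{prop:digits}
Let $2\le r<\infty$ and $0<s<1/(2r^2)$. There is a compact set $K\subset\R^d$ with $\hdim(K)=s$ such that, for every $f\in\Diff^r$,
\[
\fdim(f(K))\le\frac{2s}{r(1-r^2s)}.
\]
\end{proposition}
\begin{proof}
Let $n$ run through a sequence of integers whose consecutive ratios tend to infinity. Let $S$ be the set of positive integers outside all the intervals $(sn,n]$ and $((1+rs)n,rn]$, and put
\[
E:=\Bigl\{\sum_{j\in S}\epsilon_j2^{-j}:\epsilon_j\in\{0,1\}\Bigr\},\qquad K:=E\times\{0\}^{d-1}.
\]
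The densities of $S$ in $[1,n]$ and in $[1,rn]$ tend to $s$ and $s+s/r$ respectively, so the lower density of $S$ is $s$. This is the Hausdorff dimension of $E$ (see \cite[Sec.\ 1.3 and 1.4]{BP}).

Let $\rho:=2^{-n}$ and $\delta:=2^{-\lfloor(1+rs)n\rfloor}$. Truncate $u\in E$ after the first $n$ digits, and call the result $z$. The possible values of $z$ are at most $\rho^{-s}$ in number and are $\rho^s$-separated. We have $0\le u-z\le\rho$ and $u=z+k\delta+O(\rho^r)$, where $k$ is an integer with $0\le k\le\rho/\delta\le\rho^{-rs}$. Let $f_1$ be the first coordinate of $f$ and let $m:=\lfloor r\rfloor$. By Taylor's formula,
\[
f_1(u\eone)-f_1(z\eone)=\sum_{i=1}^mb_ik^i+O(\rho^r),
\]
where the $b_i$ depend on $z$ and $n$ but not on $u$.

Fix $1<\beta<r-r^3s$ and put $H:=\lceil12m\rho^{-rsm}\rceil$. By Dirichlet's theorem there is an integer $1\le p\le H^m$ such that $\lambda:=p\rho^{-\beta}$ satisfies $\|\lambda b_i\|\le1/H$ for all $i\le m$. Then $\|\lambda\sum_ib_ik^i\|\le1/12$, while $\lambda\rho^r\lesssim\rho^{r-\beta-r^3s}\to0$. Thus \eqref{eq:resonance} holds with $\xi=\lambda\eone$ for large $n$. Apply Lemma \ref{lem:obstruction} and let $\beta\uparrow r-r^3s$.
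\end{proof}

Combining this, as $s\to0$, with Theorem \ref{thm:C2}, we obtain the following.

\begin{corollary}\label{cor:theta}
For every $d\ge1$ and every $r\in[1,\infty]$ we have $\Theta(r)=\min\{1,2/r\}$.
\end{corollary}

To reach all dimensions $s<d$, and to prepare for Section \ref{sec:complexity}, we need a more flexible construction. We will build sets which satisfy \eqref{eq:resonance} for all maps whose second derivative lies in a prescribed region.

Let $\mathcal Q$ be the space of real quadratic forms on $\R^d$. It has a basis of monomials $m_1,\dots,m_D$, where $D=d(d+1)/2$, and we let $|Q|$ be the largest absolute value of a coefficient of $Q$. For $f\in\Diff^2$ and $z\in\R^d$ define $Q_{f,z}\in\mathcal Q$ by
\[
Q_{f,z}(x):=\tfrac12\,\eone\cdot f'(z)^{-1}f''(z)[x,x].
\]
For $d=1$ this is $f''(z)x^2/(2f'(z))$. If $f\in\Diff^r$ with $2<r\le3$ and $f'(z)^{\mathsf T}\xi=\lambda\eone$, then
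\begin{equation}\label{eq:taylor}
\xi\cdot\bigl(f(z+x)-f(z)\bigr)=\lambda\bigl(x_1+Q_{f,z}(x)+O(|x|^r)\bigr),
\end{equation}
uniformly for $z$ and $x$ in bounded sets.

For $0<t<d$ and a smooth $\Z^d$-periodic function $H$, put
\[
\|H\|_{t,2}:=\Bigl(\sum_{k\in\Z^d}\jap k^{t-d}|\widehat H(k)|^2\Bigr)^{1/2},\qquad\|H\|_{t,\infty}:=\sup_{k\in\Z^d}\jap k^{t/2}|\widehat H(k)|.
\]
For compactly supported functions and measures we use the same notation, with the integral and the supremum over $\R^d$. The first norm controls Hausdorff dimension and the second one Fourier dimension. If $u\in C_c^\infty(\R^d)$, then $\widehat{uH}(\xi)=\sum_k\widehat H(k)\widehat u(\xi-k)$. Since $\widehat u$ decays rapidly, this gives
\begin{equation}\label{eq:product}
\|uH\|_{t,p}+\Bigl|\int uH\Bigr|\le C_u\|H\|_{t,p}\qquad(p=2,\infty).
\end{equation}

We now describe one step of the construction. Its data are $p\in\{2,\infty\}$, a number $s\in(0,d)$, a form $Q=\sum_iq_im_i$, and a number $\eps$ with
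\[
0<\eps\le\eps(s):=\frac{\min\{1,d-s\}}{100dD}.
\]
\textit{When $p=\infty$ we require $s\le1/3$ and $Q\ne0$.} Put $c:=1/(100D)$ and fix three smooth non-negative functions:
\begin{itemize}
\item $\chi$ on $\R^d$, with integral $1$ and support in $B(0,1)$;
\item $\varphi$ on $\R$, $1$-periodic, with mean $1$ and support in $\{u:\|u\|\le1/100\}$;
\item $\psi$ on $\R$, with integral $1$ and support in some interval $[-b,b]$.
\end{itemize}
When $p=\infty$ we also fix an index $\iota$ with $q_\iota\ne0$ and require that
\begin{equation}\label{eq:zeros}
\widehat\psi(jq_\iota/c)=0\qquad\text{for all }j\in\Z\setminus\{0\}.
\end{equation}
This is achieved by convolving a bump function with the uniform density on an interval of length $c/|q_\iota|$. Finally, let $U(Q):=\{Q'\in\mathcal Q:|Q'-Q|<c^2/b\}$.

For small $\rho>0$ we choose points $z_1,\dots,z_M\in[0,1)^d$ and numbers $\tau_1,\dots,\tau_M$, in such a way that $Z_\rho:=\{z_1,\dots,z_M\}+\Z^d$ is $\rho$-sparse.
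\begin{description}
\item[Case $p=2$.] Let $M:=\lceil\rho^{-s/d}\rceil^d$, $Z_\rho:=M^{-1/d}\Z^d$ and $\tau_l:=1$.
\item[Case $p=\infty$.] Let $M:=\lceil\rho^{-s}\rceil$ and $\tau_l:=1+l\rho^{3/4}$. We choose the points so that
\begin{equation}\label{eq:centers}
\Bigl|\frac1M\sum_le(-k\cdot z_l)\Bigr|\le M^{-1/2}\log(1/\rho)\qquad(k\in\Z^d,\ 0<|k|\le\rho^{-2}).
\end{equation}
Independent uniform points satisfy \eqref{eq:centers} with probability tending to $1$, by Hoeffding's inequality and a union bound. Sparseness fails with probability $O(M^2(\rho\log(1/\rho))^d)$, which tends to $0$.
\end{description}
In both cases $\tau_l=1+O(\rho^{5/12})$. Put $J:=\rho^{-\eps}$ and $a_i:=\rho^{-2}J^{1-3i}$ for $0\le i\le D$, and define
\begin{gather*}
P_{l,0}(x):=\tau_la_0x_1+JQ(x/\rho),\qquad P_{l,i}(x):=\tau_la_ix_1+c\,m_i(x/\rho)\quad(1\le i\le D),\\
G_l(x):=\rho^{-d}\chi(x/\rho)\,\varphi(P_{l,0}(x))\prod_{i=1}^D\psi_J(P_{l,i}(x)),
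\end{gather*}
where $\psi_J(u):=J\sum_{n\in\Z}\psi(J(u+n))$. Let $F_\rho$ be the $\Z^d$-periodization of $M^{-1}\sum_lG_l(\cdot-z_l)$. It is smooth, non-negative, and supported in the disjoint balls $B(z,\rho)$ with $z\in Z_\rho$.

For $\bj=(j_0,\dots,j_D)\in\Z^{D+1}$ we have
\begin{equation}\label{eq:combination}
\sum_{i=0}^Dj_iP_{l,i}(x)=\tau_l\lambda_\bj x_1+Q_\bj(x/\rho),\qquad\lambda_\bj:=\sum_{i=0}^Dj_ia_i,\quad Q_\bj:=j_0JQ+c\sum_{i=1}^Dj_im_i.
\end{equation}
Many of these phases are close to an integer on the support of $G_l$. There are enough of them to match every second derivative near the prescribed one.

\begin{lemma}\label{lem:resonant}
Let $f\in\Diff^r$ with $r>2+\eps$, and let $\rho$ be sufficiently small. For every $z\in Z_\rho\cap[-1,2]^d$ with $Q_{f,z}\in U(Q)$ there is $\xi$ with $|\xi|\gtrsim\rho^{-2-\eps}$ such that $\|\xi\cdot(f(x)-f(z))\|\le1/6$ for all $x\in\spt F_\rho\cap B(z,\rho)$.
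\end{lemma}
\begin{proof}
We may assume $r\le3$. Let $z\equiv z_l$ modulo $\Z^d$. Put $j_0:=1$, and obtain $j_1,\dots,j_D$ by rounding the coefficients of $J(Q_{f,z}-Q)/c$ towards zero. Then $|j_i|\le cJ/b$ for $i\ge1$, and $|Q_\bj-JQ_{f,z}|\le c$. The number $\lambda:=\tau_l\lambda_\bj$ satisfies
\[
\rho^2\lambda=J+O(J^{-1})+O(J\rho^{5/12})=J+o(1).
\]
Define $\xi$ by $f'(z)^{\mathsf T}\xi=\lambda\eone$, so that $|\xi|\gtrsim\rho^{-2-\eps}$. We have $\lambda\rho^r\to0$. By \eqref{eq:taylor} and \eqref{eq:combination}, for $|x|\le\rho$,
\[
\Bigl|\xi\cdot\bigl(f(z+x)-f(z)\bigr)-\sum_ij_iP_{l,i}(x)\Bigr|\le Dc+o(1)=\frac1{100}+o(1).
\]
If moreover $z+x\in\spt F_\rho$, then $\|P_{l,0}(x)\|\le1/100$ and $\|P_{l,i}(x)\|\le b/J$ for $i\ge1$. Hence $\|\sum_ij_iP_{l,i}(x)\|\le2/100$, and the claim follows.
\end{proof}

At the same time, $F_\rho$ is close to the constant $1$.

\begin{lemma}\label{lem:flat}
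For every $t\in(0,s)$ we have $\|F_\rho-1\|_{t,p}\to0$ as $\rho\to0$.
\end{lemma}
\begin{proof}
Expanding $\varphi$ and $\psi_J$ in Fourier series gives
\[
G_l(x)=\sum_\bj\gamma_\bj\,\rho^{-d}\chi(x/\rho)\,e\bigl(\tau_l\lambda_\bj x_1+Q_\bj(x/\rho)\bigr),\qquad\gamma_\bj:=\widehat\varphi(j_0)\prod_{i=1}^D\widehat\psi(j_i/J).
\]
Note that $|\gamma_\bj|\le1$. With $I_\bj(\eta):=\int\chi(u)e(Q_\bj(u)-\eta\cdot u)\,du$ and $\omega_{l,\bj}:=\tau_l\lambda_\bj\eone$, we get
\begin{equation}\label{eq:expansion}
\widehat{F_\rho}(k)=\frac1M\sum_{l,\bj}e(-k\cdot z_l)\,\gamma_\bj\,I_\bj\bigl(\rho(k-\omega_{l,\bj})\bigr).
\end{equation}
Let $|\bj|:=\max_i|j_i|$. Write $F_\rho=F^0+F^1+F^2$, according to whether $\bj=0$, $0<|\bj|\le J^2$ or $|\bj|>J^2$. We call a contribution to \eqref{eq:expansion} \textit{negligible} if it is $O_L(\rho^L\jap k^{-L})$ for every $L$.

\textit{The term $F^0$.} We have $\widehat{F^0}(k)=\widehat\chi(\rho k)M^{-1}\sum_le(-k\cdot z_l)$, and in particular $\widehat{F^0}(0)=1$. If $p=\infty$, then \eqref{eq:centers} and the decay of $\widehat\chi$ give $\|F^0-1\|_{t,\infty}\lesssim\rho^{(s-t)/2}\log(1/\rho)$. If $p=2$, then
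\[
\|F^0-1\|_{t,2}^2\le\sum_{k\in M^{1/d}\Z^d\setminus\{0\}}|k|^{t-d}|\widehat\chi(\rho k)|^2\lesssim M^{-1}\rho^{-t}\le\rho^{s-t}.
\]

\textit{The term $F^2$.} If $|\bj|>J^2=\rho^{-2\eps}$, then $|\bj|/J\ge|\bj|^{1/2}$, so $\gamma_\bj=O_{L'}(|\bj|^{-L'})$ for every $L'$. Integrating by parts in $x$ gives $I_\bj(\rho(k-\omega_{l,\bj}))=O_L((|\bj|\rho^{-3})^L\jap k^{-L})$. Taking $L'$ much larger than $L/\eps$, we see that $F^2$ is negligible.

\textit{The term $F^1$ away from the frequencies $\omega_{l,\bj}$.} From now on $0<|\bj|\le J^2$. We have $|\omega_{l,\bj}|\le\rho^{-3}$ and $|Q_\bj|\lesssim J^3\le\rho^{-1/16}$. Integration by parts gives $I_\bj(\eta)=O_L((\rho^{1/16}|\eta|)^{-L})$. Hence, if $\Delta:=|k-\omega_{l,\bj}|\ge\rho^{-9/8}$, then
\[
I_\bj(\rho(k-\omega_{l,\bj}))=O_L\bigl((\rho^{17/16}\Delta)^{-L}\bigr)=O_L(\Delta^{-L/18}).
\]
Since $\Delta\ge\rho^{-1}$ and $\jap k\le3\Delta^3$, all such terms together are negligible.

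Next, let $\bj\ne\bj'$ have entries bounded by $J^2$, one of them possibly being zero. Looking at the first index where they differ, we find
\begin{equation}\label{eq:separation}
|\lambda_\bj-\lambda_{\bj'}|\ge a_D/2\ge\rho^{-2+3/100}/2.
\end{equation}
In particular $|\omega_{l,\bj}|\ge a_D/2$, so $\widehat{F^1}(k)$ is negligible for $|k|\le a_D/4$.

\textit{The term $F^1$ when $p=2$.} There are $O(J^{2D+2})$ indices $\bj$. Since the balls are disjoint, each of them contributes a function of $L^2$ norm $O((M\rho^d)^{-1/2})$. By Parseval's identity,
\[
\|F^1\|_{t,2}^2\lesssim o(1)+a_D^{s-d}J^{4D+4}\rho^{s-d}\le o(1)+\rho^{d-s}J^{11dD}.
\]
This tends to $0$ because $\eps\le\eps(s)$.

\textit{The term $F^1$ when $p=\infty$.} The frequencies $\omega_{l,\bj}$ are pairwise more than $2\rho^{-9/8}$ apart. Indeed, by \eqref{eq:separation}, their distance is at least $\rho^{3/4}a_D/2$ when they have the same $\bj$, and at least $a_D/2-O(\rho^{5/12}\rho^{-2}J^3)\ge a_D/4$ otherwise. For each $k$ there is thus at most one term left to estimate, and for that term $|k|$ is comparable to $|\lambda_\bj|$. We claim that
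\begin{equation}\label{eq:peak}
|\gamma_\bj|\sup_\eta|I_\bj(\eta)|\lesssim(1+\rho^2|\lambda_\bj|)^{-1/2}.
\end{equation}
We have $\rho^2|\lambda_\bj|\le|j_0|J+2$, so this is trivial if $j_0=0$. Suppose $j_0\ne0$, and let $v:=j_0Jq_\iota+cj_\iota$ be the coefficient of $m_\iota$ in $Q_\bj$. The form $Q_\bj$ has an eigenvalue of absolute value $\gtrsim|v|$. Van der Corput's lemma \cite[Ch.\ VIII, \S1]{Stein}, applied in the corresponding direction, gives $|I_\bj|\lesssim(1+|v|)^{-1/2}$. On the other hand, by \eqref{eq:zeros}, the number $j_\iota/J$ is at distance $|v|/(cJ)$ from a zero of $\widehat\psi$. Therefore
\[
|\widehat\psi(j_\iota/J)|\lesssim\min\{1,|v|/J\}\le(|v|/J)^{1/2}.
\]
As $|\widehat\varphi(j_0)|\lesssim|j_0|^{-1/2}$, the left-hand side of \eqref{eq:peak} is $O((|j_0|J)^{-1/2})$. This proves the claim.

By \eqref{eq:peak}, the remaining term is $O(M^{-1}(\rho^2|k|)^{-s/2})=O(|k|^{-s/2})$. It occurs only for $|k|\ge a_D/4$, so $\|F^1\|_{t,\infty}\lesssim o(1)+a_D^{(t-s)/2}\to0$.
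\end{proof}

We iterate this step by means of an infinite product, as in Kaufman's construction \cite{Kaufman81}.

\begin{theorem}\label{thm:rigid}
For $r>2$ and $0<s<d$ put $\beta(r,s):=\min\{r,2+\eps(s)\}$.
\begin{enumerate}
\item For every $s\in(0,d)$ there is a compact set $E_s\subset[0,1]^d$ with $\hdim(E_s)=s$ such that
\[
\fdim(f(E_s))\le2s/\beta(r,s)<s
\]
for all $r>2$ and all $f\in\Diff^r$.
\item For every $s\in(0,1/3]$ there is a compact Salem set $R_s\subset[0,1]^d$ of dimension $s$ such that
\[
\fdim(f(R_s))\le2s/\beta(r,s)<s
\]
for all $r>2$ and all $f\in\Diff^r$ with $Q_{f,z}\ne0$ for every $z\in R_s$.
\end{enumerate}
\end{theorem}
\begin{proof}
Take $p=2$ and $\mathcal Q':=\mathcal Q$ for the first statement, and $p=\infty$ and $\mathcal Q':=\mathcal Q\setminus\{0\}$ for the second one. Choose countably many $Q\in\mathcal Q'$ such that the open sets $U(Q)$ cover $\mathcal Q'$. List all the pairs $(Q,\eps)$, where $Q$ is one of these forms and $\eps\in(0,\eps(s)]$ is rational, so that each pair appears infinitely often. Fix positive numbers $t_n\uparrow s$ with $t_n<s$.

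Let $u_0$ be a smooth probability density supported in $[0,1]^d$. Given $u_{n-1}$, let $F_n$ be the function $F_{\rho_n}$ associated with the $n$-th pair, and put $u_n:=u_{n-1}F_n$. By Lemma \ref{lem:flat} and \eqref{eq:product}, we can choose $\rho_n<1/n$ so that
\[
\|u_n-u_{n-1}\|_{t_n,p}+\Bigl|\int(u_n-u_{n-1})\Bigr|\le2^{-n-1}.
\]
Let $\mu$ be a weak limit point of the measures $u_n\,dx$. It has mass at least $1/2$ and is supported in
\[
K:=[0,1]^d\cap\bigcap_{n\ge1}\spt F_n.
\]
The norms increase with $t$, so $\sup_n\|u_n\|_{t,p}<\infty$ and hence $\|\mu\|_{t,p}<\infty$ for all $t<s$. If $p=2$, then $\hdim(K)\ge s$ by \eqref{eq:energy}. If $p=\infty$, then $\fdim(K)\ge s$. Along the occurrences of any fixed pair, $K$ is covered by $O(\rho_n^{-s})$ balls of radius $\rho_n$, so $\hdim(K)\le s$. Thus $\hdim(K)=s$, and $K$ is Salem when $p=\infty$.

Now let $f\in\Diff^r$ satisfy $Q_{f,x}\in\mathcal Q'$ for all $x\in K$, and fix a rational $\eps>0$ with $2+\eps<\beta(r,s)$. Let $x\in K$. By continuity, there are a listed form $Q$ and $h\in(0,1/2)$ such that $Q_{f,z}\in U(Q)$ for all $z\in B(x,2h)$. Consider the scales $\rho_n$ at which the pair $(Q,\eps)$ is used, and the balls $B(z,\rho_n)$, $z\in Z_{\rho_n}$, that meet $K\cap B(x,h)$. Lemmas \ref{lem:resonant} and \ref{lem:obstruction} give
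\[
\fdim\bigl(f(K\cap B(x,h))\bigr)\le2s/(2+\eps).
\]
By compactness and Theorem \ref{thm:stable}, the same bound holds for $f(K)$. It remains to let $2+\eps\uparrow\beta(r,s)$.
\end{proof}

On the line, $R_s$ is a Salem set that stops being Salem under every smooth diffeomorphism whose second derivative does not vanish on it. This is the opposite of the behavior of the self-similar sets in \cite{Kaufman84,MS}, for which nonlinearity creates Fourier decay.

\section{The complexity of being diffeomorphic to a Salem set}\label{sec:complexity}

By Theorem \ref{thm:C2}, $\Salem^r=\hyp([0,1]^d)$ for $r\le2$. In this section we find the complexity of $\Salem^r$ for the other values of $r$. We begin with the upper bound.

\begin{proposition}\label{prop:upper}
For every $r\in[1,\infty]$, the family $\Salem^r$ is $\ana$.
\end{proposition}
\begin{proof}
Let $m:=\lfloor r\rfloor$, or $m:=\infty$ if $r=\infty$. Let $X$ be the Polish space $C^m(\R^d,\R^d)$, with locally uniform convergence of the derivatives. The pairs $(f,g)\in X^2$ such that $f$ is $C^r$ and $f\circ g=g\circ f=\id$ form a Borel set, and their first components are exactly the elements of $\Diff^r$. The map $(K,f)\mapsto f(K)$ is continuous. By Theorem \ref{thm:MV}, $\Salem^r$ is therefore the projection of a Borel subset of $\hyp([0,1]^d)\times X^2$.
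\end{proof}

For the lower bound we use deformed copies of the sets $R_s$, placed near the origin. Each copy keeps its Fourier dimension only under maps with a prescribed second derivative. The regularity of the map then forces these prescriptions to be consistent with each other.

\begin{lemma}\label{lem:reduction}
There is a continuous map $T\mapsto K_T$ from the trees on $\N$ to $\hyp([0,1]^d)$ such that $\hdim(K_T)=1/3$ and
\begin{itemize}
\item if $T$ has an infinite branch, then $K_T\in\Salem^\infty$;
\item if $T$ has no infinite branch, then $K_T\notin\Salem^r$ for every $r>2$.
\end{itemize}
\end{lemma}
\begin{proof}
For $\sigma\in\N^{<\N}$ we choose an interval $I_\sigma=(\kappa_\sigma-\ell_\sigma,\kappa_\sigma+\ell_\sigma)$ and a number $h_\sigma\in\{4^{-n}:n\ge1\}$ with the following properties:
\begin{enumerate}
\item[(a)] the $h_\sigma$ are distinct and $h_\sigma\le\exp(-1/\ell_\sigma)$;
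\item[(b)] the intervals $I_{\sigma^\frown i}$, $i\in\N$, are pairwise disjoint, contained in $I_\sigma$, and contained in $B(\kappa_\sigma,\exp(-1/h_\sigma))$.
\end{enumerate}
To do so, start with $I_\emptyset=(-1,1)$ and enumerate the strings so that each comes after its proper prefixes. On reaching $\sigma$, choose first $h_\sigma$ and then all the $I_{\sigma^\frown i}$. Put $C_\sigma:=[h_\sigma,2h_\sigma]^d$.

For $v\in C_c^\infty(\R)$ define
\[
\Phi_v(x):=\Bigl(\int_0^{x_1}\exp\Bigl(2\int_0^uv\Bigr)du,\ x_2,\dots,x_d\Bigr).
\]
Then $\Phi_v\in\Diff^\infty$ and $Q_{\Phi_v,z}(x)=v(z_1)x_1^2$. Fix $\zeta\in C_c^\infty(\R)$ equal to $1$ on $[0,1]$. Let $g_\sigma$ be $\Phi_{\kappa_\sigma\zeta}$ followed by a dilation and a translation, chosen so that $g_\sigma(C_\sigma)\supset[0,1]^d$. Composing on the left with an affine map does not change $Q$, so $Q_{g_\sigma,z}(x)=\kappa_\sigma x_1^2$ for $z\in C_\sigma$.

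Fix a strictly increasing sequence of positive numbers $s_n\to1/3$. Using the sets of Theorem \ref{thm:rigid}, define
\[
K_\sigma:=g_\sigma^{-1}(R_{s_{|\sigma|}})\subset C_\sigma,\qquad K_T:=\{0\}\cup E_{1/3}\cup\bigcup_{\sigma\in T}K_\sigma.
\]
Every neighborhood of $0$ contains all but finitely many $C_\sigma$. Hence $K_T$ is compact and depends continuously on $T$. Clearly $\hdim(K_T)=1/3$.

Suppose that $T$ has an infinite branch, with initial segments $\sigma_0,\sigma_1,\dots$. By (b), the sequence $\kappa_{\sigma_n}$ has a limit $\kappa$, and $|\kappa_{\sigma_n}-\kappa|\le\exp(-1/h_{\sigma_n})$. Take a smooth function $\eta$ that is supported in $(3/4,3)$ and equal to $1$ on $[1,2]$, and put
\[
v(u):=\kappa\zeta(u)+\sum_n(\kappa_{\sigma_n}-\kappa)\,\eta(u/h_{\sigma_n}).
\]
The series converges in every $C^L$ norm, so $v\in C_c^\infty(\R)$. Its terms have disjoint supports, so $v=\kappa_{\sigma_n}$ on $[h_{\sigma_n},2h_{\sigma_n}]$. On this interval, the first coordinates of $\Phi_v$ and of $g_{\sigma_n}$ are non-constant solutions of $y''=2\kappa_{\sigma_n}y'$. Thus, on $C_{\sigma_n}$, the map $\Phi_v$ is $g_{\sigma_n}$ followed by an invertible affine map. It follows that $\Phi_v(K_T)$ contains an affine copy of $R_{s_n}$ for every $n$. Its Fourier dimension is then $1/3$, and $K_T\in\Salem^\infty$.

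Conversely, suppose that $f(K_T)$ is Salem for some $f\in\Diff^r$ with $r>2$. We may assume $r<3$. Since $\eps(s)\ge\eps(1/3)$ for $s\le1/3$, the upper bounds in Theorem \ref{thm:rigid} for these $s$ are all at most
\[
t:=\frac{2}{3\beta(r,1/3)}<\frac13.
\]
In particular $\fdim(f(E_{1/3}))\le t$, so Theorem \ref{thm:stable} gives $\sup_{\sigma\in T}\fdim(f(K_\sigma))=1/3$. The supremum is not attained, because $\fdim(f(K_\sigma))\le s_{|\sigma|}$. Hence the set
\[
T':=\{\sigma\in T:\fdim(f(K_\sigma))>t\}
\]
is infinite.

Let $\sigma\in T'$, and write $g:=g_\sigma$ and $\tilde f:=f\circ g^{-1}$. We have $f(K_\sigma)=\tilde f(R_{s_{|\sigma|}})$. By Theorem \ref{thm:rigid}, there is $z\in K_\sigma$ with $Q_{\tilde f,g(z)}=0$. The matrix $g'(z)$ is diagonal, so the chain rule gives
\[
Q_{f,z}(x)=Q_{g,z}(x)+\frac{Q_{\tilde f,g(z)}(g'(z)x)}{\partial_1g_1(z)}=\kappa_\sigma x_1^2.
\]
Let $\kappa$ be the coefficient of $x_1^2$ in $Q_{f,0}$. The map $z\mapsto Q_{f,z}$ is $(r-2)$-H\"older on $[0,1]^d$, so $|\kappa-\kappa_\sigma|\le Ch_\sigma^{r-2}$ with $C$ independent of $\sigma$. By (a), for all but finitely many $\sigma$,
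\[
Ch_\sigma^{r-2}<\frac1{\log(1/h_\sigma)}\le\ell_\sigma.
\]
Therefore $\kappa\in I_\sigma$ for infinitely many $\sigma\in T$. By (b) these strings are pairwise comparable, and so they determine an infinite branch of $T$.
\end{proof}

\begin{theorem}\label{thm:complete}
For every $d\ge1$ and every $r\in(2,\infty]$, the family $\Salem^r$ is $\ana$-complete. Moreover, there is no Borel set $X$ with $\Salem^\infty\subset X\subset\bigcup_{r>2}\Salem^r$.
\end{theorem}
\begin{proof}
Let $\Salem^\infty\subset X\subset\bigcup_{r>2}\Salem^r$. By Lemma \ref{lem:reduction}, $K_T\in X$ if and only if $T$ has an infinite branch. Hence $X$ is not Borel, and it is $\ana$-complete as soon as it is $\ana$. By Proposition \ref{prop:upper}, this applies to $X=\Salem^r$.
\end{proof}

\section{Final remarks}

Theorem \ref{thm:C2} shows that no property invariant under $\Diff^2$ can prevent a Borel set from being Salem. For instance, every $C^2$ submanifold of $\R^d$, of any dimension and codimension, becomes Salem after an arbitrarily small $C^2$ perturbation.\footnote{By the same theorem there are $m$-dimensional $C^r$ submanifolds of any codimension with Fourier dimension at least $2m/r$. Thus the bound $m-1/3$ of \cite{Denson}, proved for smooth submanifolds of large codimension, does not extend to all the classes $C^{2+\alpha}$ mentioned in Section 2 of that paper.} Likewise, conjugating a system of contracting similarities by such a perturbation produces a $C^2$ iterated function system whose attractor is Salem.

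Theorem \ref{thm:random} also applies between spaces of different dimensions. If $A\subset\R^n$ is Borel and $g\colon\R^n\to\R^d$ is locally Lipschitz, then $(g+W_2)(A)$ is almost surely a Salem set of dimension $\min\{d,\hdim(A)\}$, because locally Lipschitz maps do not increase Hausdorff dimension. This is a nonlinear version of Marstrand's projection theorem for the Fourier dimension.

Two questions remain open. First, Theorem \ref{thm:rigid} requires $s<d$, and we do not know whether every compact set of Hausdorff dimension $d$ has a Salem image under a $C^\infty$ diffeomorphism. Second, for a set of small dimension $s$, Theorem \ref{thm:analytic} guarantees a smooth image of Fourier dimension at least $s^2/(200d)$. Proposition \ref{prop:digits} with $r=1/(2\sqrt s)$ shows that no more than $6s^{3/2}$ can be guaranteed. We do not know the correct exponent.

\end{document}
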